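\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\mm}{\mathfrak{m}}
\allowdisplaybreaks

\begin{document}
\title[The Obata theorem for $\sigma_k$-curvature]{The Obata theorem for $\sigma_k$-curvature holds only for $k\leq 2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
On a compact Einstein manifold of positive scalar curvature, an admissible conformal metric of constant $\sigma_k$-curvature is known to be Einstein if $k\leq2$ or if the manifold is locally conformally flat. We show that this fails in general for every $k\geq3$. In each sufficiently large even dimension $n$, a single explicit Einstein manifold gives a counterexample for all $3\leq k\leq n$. We also give counterexamples on the spheres of dimensions five to nine.
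\end{abstract}
\maketitle

\section{Introduction}

Let $(M^n,g)$ be a closed connected Riemannian manifold with $n\geq3$, and let
$$A_g=\frac{1}{n-2}\left(Ric_g-\frac{\mathrm{Scal}_g}{2(n-1)}g\right)$$
be its Schouten tensor. The $\sigma_k$-curvature $\sigma_k(A_g)$ is the $k$-th elementary symmetric function of the eigenvalues of $g^{-1}A_g$. The metric is called \emph{$k$-admissible} if these eigenvalues lie everywhere in the cone
$$\Gamma_k=\{\lambda:\sigma_1(\lambda)>0,\dots,\sigma_k(\lambda)>0\}.$$
The $\sigma_k$-Yamabe problem of Viaclovsky \cite{Via} asks for a $k$-admissible metric of constant $\sigma_k$-curvature in a given conformal class. For $k=1$ this is the Yamabe problem, and for $k\geq2$ it is a fully nonlinear elliptic equation.

Obata \cite{Obata} proved that a metric of constant scalar curvature which is conformal to an Einstein metric $g_0$ is itself Einstein, and is a constant multiple of $g_0$ unless $(M,g_0)$ is a round sphere. One would like to know which other curvature quantities have this property. V\'etois \cite{Vetois} showed that the Q-curvature does, when $g_0$ has positive scalar curvature. Case \cite{Case} treated the combinations $Q+a\sigma_2$, extending a result of Gursky \cite{Gursky} on $\mathbb S^4$. Li and Wei \cite{LW} derived Liouville theorems from the integral identity behind these works, and Wu \cite{Wu1} found the sharp lower threshold for $a$. The sixth-order Q-curvature was treated by Lin and Wu \cite{LinWu}.

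For the $\sigma_k$-curvatures there are two results.

\begin{theorem}\label{thm:Via}(Viaclovsky \cite{Via})
Suppose that $g_0$ has constant positive sectional curvature and $1\leq k\leq n$. Then every $k$-admissible metric $g\in[g_0]$ of constant $\sigma_k$-curvature is Einstein.
\end{theorem}

\begin{theorem}\label{thm:two}(Obata \cite{Obata}, Gursky--Streets \cite{GS}, Wu \cite{Wu2})
Suppose that $g_0$ is Einstein with positive scalar curvature and $k\leq2$. Then every $k$-admissible metric $g\in[g_0]$ of constant $\sigma_k$-curvature is Einstein.
\end{theorem}

\begin{remark}
The case $k=2$ of Theorem \ref{thm:two} was suggested by Chang, Gursky and Yang \cite{CGY}. It is proved in \cite{GS} for $n=4$, and in \cite{Wu2} for $n\geq5$ without assuming admissibility. Li and Li \cite{LiLi} extended Theorem \ref{thm:Via} to general elliptic functions of $A_g$.
\end{remark}

This leaves the question whether Theorem \ref{thm:two} holds for $k\geq3$. The proof of Theorem \ref{thm:Via} does not decide it, because the higher Newton tensors of $A_g$ need not be divergence free when the Weyl tensor is nonzero. Our main result answers the question negatively for every $k\geq3$.

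\begin{theorem}\label{thm:main}
There is an integer $n_0$ such that for every even $n\geq n_0$ there is a closed simply connected Einstein manifold $(M^n,g_0)$ of positive scalar curvature with the following property. For every $3\leq k\leq n$, the class $[g_0]$ contains a smooth $k$-admissible metric of constant $\sigma_k$-curvature which is not Einstein.
\end{theorem}

Thus, on this manifold, the Obata theorem for $\sigma_k$ holds if and only if $k\leq2$. The manifold is an $\mathbb S^2$-bundle over $\mathbb{CP}^{n/2-1}$, and $g_0$ is one of the explicit metrics of B\'erard-Bergery \cite{BB} and Page--Pope \cite{PP}.

The failure also occurs in low dimensions, even on spheres. For $5\leq n\leq9$, B\"ohm \cite{Bohm} constructed infinite sequences of non-round Einstein metrics on $\mathbb S^n$, which are recalled in Section \ref{sec:3}.

\begin{theorem}\label{thm:Bohm}
Let $5\leq n\leq9$ and $4\leq k\leq n$, with $(n,k)\neq(5,4)$. Let $g_j$ be one of B\"ohm's sequences on $\mathbb S^n$. For all large $j$, the class $[g_j]$ contains a smooth $k$-admissible metric $g$ with $\sigma_k(A_g)=1$ which is not Einstein. If $(n,k)=(5,5)$ or $(6,4)$, the number of such metrics tends to infinity with $j$.
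\end{theorem}

\begin{remark}
The integer $n_0$ comes from a compactness argument and is not explicit. We make no claim about the other pairs $(n,k)$ with $n\geq4$ and $k\geq3$.
\end{remark}

Both theorems rest on an identity for conformal factors depending on one variable (Theorem \ref{thm:identity}). On the round sphere, the radial $\sigma_k$ equation has a first integral \cite{Via,CHY}, which we call the mass. On a cohomogeneity one Einstein manifold the mass is no longer conserved. Its derivative has two terms, one from the concavity of the equation and one from the failure of the orbits to be umbilic. For $k\geq3$ the first can outweigh the second. Following the scheme which B\"ohm \cite{Bohm} used for the Einstein equation, we shoot from both singular orbits and match the two solutions on the orbit of maximal volume. The match exists because the difference of the two masses changes sign.

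In Section \ref{sec:2} we prove the mass identity and deduce from it a propagation lemma and a matching lemma, with constants independent of $n$ and $k$. In Section \ref{sec:3} we prove Theorems \ref{thm:main} and \ref{thm:Bohm}.

\section{A mass identity on conformally Einstein manifolds}\label{sec:2}

Throughout, $N=n-1$ and $Ric_{g_0}=Ng_0$. For $g=v^{-2}g_0$, let $\lambda\in\mathbb R^n$ be the eigenvalues of
$$2g^{-1}A_g=2v\nabla^2v+(v^2-|\nabla v|^2)\,\mathrm{Id},$$
where the right side is computed with $g_0$. Put $H_j=\sigma_j/\binom nj$. After scaling, the equation to be solved is
\begin{equation}\label{eq}
H_k(\lambda)=1.
\end{equation}
Since $\Gamma_k$ is a connected component of $\{\sigma_k>0\}$, a solution is admissible as soon as it is admissible at one point. We refer to \cite{CNS} for the standard properties of $\Gamma_k$.

We consider backgrounds which, away from two singular orbits, have the form
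\begin{equation}\label{warp}
g_0=\ud t^2+f_1(t)^2\bar g_1+f_2(t)^2\bar g_2,\qquad 0<t<L.
\end{equation}
Here $\bar g_1+\bar g_2$ is a fixed metric on the principal orbit, and $\bar g_i$ has rank $d_i$, with $d_1+d_2=N$. A dot denotes $\ud/\ud t$. Set
$$h_i=\frac{\dot f_i}{f_i},\qquad h=\frac{d_1h_1+d_2h_2}{N},\qquad \Sigma=\sum_id_i(h_i-h)^2=\frac{d_1d_2}{N}(h_1-h_2)^2,$$
and let $R$ be a positive function with $\dot R=hR$. The Einstein equation in the direction $\partial_t$ reads
\begin{equation}\label{riccati}
\dot h+h^2+1+\Sigma/N=0.
\end{equation}
In particular $\ddot R\leq-R$. Hence $R$ has a unique critical point $T$, and $T\leq\pi/2$.

If $v=v(t)$, the eigenvalues are
$$\lambda_0=v^2-\dot v^2+2v\ddot v,\qquad \lambda_i=v^2-\dot v^2+2v\dot vh_i\quad(i=1,2),$$
with multiplicities $1,d_1,d_2$. We define the mean tangential eigenvalue $\tau$, the radius $S$ and the \emph{mass} $\mm$ by
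$$\tau=v^2-\dot v^2+2v\dot vh,\qquad S=R/v,\qquad \mm=S^n(\tau^k-1).$$

\begin{theorem}\label{thm:identity}(Mass identity)
For every positive function $v(t)$,
\begin{equation}\label{mass}
\dot\mm=nS^{n-1}\dot S\,\bigl(H_k(\lambda_0,\tau,\dots,\tau)-1\bigr)-\frac{2k}{N}\tau^{k-1}S^nv\dot v\,\Sigma.
\end{equation}
\end{theorem}

\begin{proof}
Differentiating $\tau$ and using \eqref{riccati}, we get
$$\dot\tau=2(vh-\dot v)(\ddot v-h\dot v)-\frac2Nv\dot v\Sigma=\frac{\dot S}{S}(\lambda_0-\tau)-\frac2Nv\dot v\Sigma.$$
Since $H_k(\lambda_0,\tau,\dots,\tau)=\tau^k+\frac kn\tau^{k-1}(\lambda_0-\tau)$, this gives \eqref{mass}.
\end{proof}

To obtain estimates which are uniform in $n$ and $k$, we use the scaled quantities
$$\zeta=k(\tau-1),\qquad \chi=\frac kn(\lambda_0-\tau),\qquad \theta=\frac{2k}{n}v|\dot v|\sqrt\Sigma,\qquad \omega=\frac{R\sqrt\Sigma}{n}.$$
Write $\psi(x)=(1+x/k)^k-1$ and $(n)_j=n(n-1)\cdots(n-j+1)$. If $\lambda=(c,\dots,c)+z$, then
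\begin{equation}\label{expand}
H_k(\lambda)-1=\sum_{j=0}^k\psi^{(j)}\bigl(k(c-1)\bigr)\frac{\sigma_j(kz)}{(n)_j}.
\end{equation}

\begin{corollary}\label{cor}
There is an absolute constant $\eta_0\in(0,1)$ with the following property. Let $3\leq k\leq n$. In the region $|\zeta|+\theta\leq\eta_0$, equation \eqref{eq} determines $\ddot v$ as a smooth function of $(t,v,\dot v)$. Its solutions satisfy $\chi=O(|\zeta|+\theta^2)$ and
\begin{equation}\label{mass2}
\dot\mm=\frac{2k}{N}S^nv\dot v\,\Sigma\left\{(k-1)\bigl(1+O(|\zeta|+\theta)\bigr)v\dot v\frac{\dot S}{S}-\tau^{k-1}\right\},
\end{equation}
with absolute implied constants.
\end{corollary}

\begin{proof}
Apply \eqref{expand} with $c=\tau$. Then $kz=(n\chi,z')$, where $\sigma_1(z')=0$ and $|z'|=n\theta$. Newton's identities give $\sigma_2(z')=-|z'|^2/2$ and, by induction, $|\sigma_j(z')|\leq|z'|^j$. Moreover $(n)_j\geq(n/e)^j$ and $|\psi^{(j)}(\zeta)|\leq e$. Thus \eqref{eq} becomes
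$$\psi(\zeta)+\bigl(\psi'(\zeta)+O(\theta^2)\bigr)\chi=\frac{n}{2N}\psi''(\zeta)\theta^2+O(\theta^3),$$
where the error terms do not involve $\chi$. This proves the first two assertions. Since $H_k(\lambda_0,\tau,\dots,\tau)-1=\psi(\zeta)+\psi'(\zeta)\chi$ and $\psi''(\zeta)=\frac{k-1}{k}(1+O(\zeta))$, formula \eqref{mass2} follows from \eqref{mass}.
\end{proof}

When $R=\sin t$ and $\Sigma=0$, the functions $\cosh a-\sinh a\cos t$ solve \eqref{eq} and have zero mass. The next lemma says that a solution which starts near one of them stays near it up to time $T$. We suppress the index of the sequence, along which $n$ and $k$ may vary.

\begin{lemma}\label{lem:prop}
For each $b\in\mathbb R$ there are $\eta_1,C>0$ such that the following holds for $0<\eta\leq\eta_1$. Consider a sequence of backgrounds \eqref{warp}, integers $3\leq k\leq n$ and times $t_0\in(0,T)$ with $R(t_0)\to0$. Put $\rho=R/R(t_0)$, and assume that
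$$|R^2+\dot R^2-1|\leq\eta,\qquad \omega\leq\eta\rho^{-n/4}\qquad\text{on }[t_0,T].$$
Let $v$ solve \eqref{eq} near $t_0$, with
$$k\log v(t_0)\to-b,\qquad k\dot v(t_0)\to0,\qquad|\zeta(t_0)|\leq\eta.$$
Then, far enough along the sequence, $v$ extends to $[t_0,T]$ and satisfies there
\begin{gather}
\left|k\dot v/R-k\sinh(b/k)\right|\leq C\eta,\qquad |\zeta|+\theta\leq C\eta\rho^{-n/4},\label{prop1}\\
C^{-1}\leq v\leq C,\qquad S\leq S(t_0)\rho^{17/16},\qquad|\dot\mm|\leq CnS^n\omega^2/R.\label{prop2}
\end{gather}
In particular, $n(|\zeta|+\theta)\to0$ at $t=T$.
\end{lemma}

\begin{proof}
Where $R\leq1/2$ we have $\dot R\geq1/2$, so $\ud t/R\leq2\,\ud\rho/\rho$. Where $R\geq1/2$ we have $\rho\to\infty$, so eventually $n\leq\rho^{n/16}$. Therefore
\begin{equation}\label{integral}
\int_{t_0}^tn\rho^{an}\frac{\ud t}{R}\leq
\begin{cases}C\rho(t)^{(a+1/16)n},&a\geq1/4,\\ C,&a\leq-1/4.\end{cases}
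\end{equation}

Let $P=k\dot v/R$. The definition of $\tau$ gives
$$P\,(2v\dot R-R\dot v)=\zeta+k(1-v^2),$$
so $P(t_0)=k\sinh(b/k)+O(\eta)$. Note also that $\theta=2v|P|\omega$. Consider the maximal subinterval of $[t_0,T]$ starting at $t_0$ on which $v$ exists, is positive, and satisfies
\begin{equation}\label{boot}
|P|<|\sinh b|+1,\qquad|\zeta|+\theta<\eta_0.
\end{equation}
On this interval $v$ is bounded above. It is bounded below because $v^2\geq\tau\geq2/3$ wherever $\dot v\leq0$. Hence $\theta\leq C\eta\rho^{-n/4}$ and $|kv\dot v\dot S/S|\leq C$, and \eqref{mass2} gives the bound for $\dot\mm$ in \eqref{prop2}.

We claim that $|\log(v/v(t_0))|\leq\frac1{16}\log\rho$. While $R$ is below a small constant, this follows from $|\dot v/v|\leq CR\leq\dot R/(16R)$. Afterwards, the left side is bounded and $\rho\to\infty$. Thus
$$\rho^{15/16}\leq S/S(t_0)\leq\rho^{17/16}.$$
By \eqref{integral} with $a=9/16$, we get $|\mm|\leq C\eta S(t_0)^n\rho^{10n/16}$. Dividing by $S^n$ gives $|\zeta|\leq C\eta\rho^{-n/4}$. Finally $\dot P=n\chi/(2vR)$, so Corollary \ref{cor} and \eqref{integral} with $a=-1/4$ give $|P-P(t_0)|\leq C\eta$.

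For small $\eta_1$ these bounds strictly improve \eqref{boot}, so the interval is all of $[t_0,T]$.
\end{proof}

\begin{lemma}\label{lem:match}
There is an absolute constant $\eta_2>0$ with the following property. Let $0<\varepsilon<b_1<b_2$. For $b\in[b_1-\varepsilon,b_2+\varepsilon]$, let $v_b^-(t)$ and $v_b^+(t)$ be smooth positive solutions of \eqref{eq} on the subsets $\{t\leq T\}$ and $\{t\geq T\}$ of $M$, with masses $\mm_b^\pm$. Assume that their Cauchy data at $T$ are continuous in $b$ and satisfy
$$n(|\zeta|+\theta)\leq\eta_2,\qquad|k\dot v_b^\pm-k\sinh(b/k)|<\varepsilon/2.$$
Assume also that, for $|b'-b|\leq\varepsilon$, the difference $\mm_b^-(T)-\mm_{b'}^+(T)$ has one strict sign when $b=b_1$ and the opposite sign when $b=b_2$. Then for some $b\in(b_1,b_2)$, the function $v_b^-$ extends to a smooth, nonconstant, admissible solution on $M$.
\end{lemma}

\begin{proof}
The function $b\mapsto k\sinh(b/k)$ has derivative at least one. So $\dot v_{b'}^+(T)-\dot v_b^-(T)$ is positive for $b'=b+\varepsilon$ and negative for $b'=b-\varepsilon$. Apply the Poincar\'e--Miranda theorem on the parallelogram $b_1\leq b\leq b_2$, $|b'-b|\leq\varepsilon$. It gives a pair $(b,b')$ for which the two solutions have the same $\dot v$ and the same $\mm$ at $T$.

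Since $h(T)=0$, we have $\mm=R^nv^{-n}((v^2-\dot v^2)^k-1)$ at $T$. The derivative of this expression in $v$ is
$$R^nv^{-n-1}\bigl(2kv^2\tau^{k-1}-n(\tau^k-1)\bigr),$$
which is positive on the interval of $v$ where $n|\zeta|\leq\eta_2$. So the two values of $v$ agree too, and by Corollary \ref{cor} the solutions join smoothly. At $T$ all eigenvalues are $1+O(\eta_2)$, which gives admissibility. Also $\dot v(T)>0$.
\end{proof}

If $g_0$ is not round, Obata's theorem shows that the metric given by Lemma \ref{lem:match} is not Einstein. To start solutions at a singular orbit we use the following standard fact.

\begin{lemma}\label{lem:start}
Let $\mathcal G(s,Y)$ be smooth and even in $s$. Suppose that $\mathcal G(0,Y_0)=0$ and that all eigenvalues of $\partial_Y\mathcal G(0,Y_0)$ are negative. Then $sY_s=\mathcal G(s,Y)$ has a smooth even solution near $s=0$ with $Y(0)=Y_0$. The zero $Y_0$ and this solution persist and vary continuously under $C^\infty$-small even perturbations of $\mathcal G$, and they vary smoothly in smooth families.
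\end{lemma}

\begin{proof}
The vector field $(s,\mathcal G)$ has a hyperbolic zero at $(0,Y_0)$. Its unstable manifold is a curve, which is a graph over $s$ and is invariant under $s\mapsto-s$. The assertions follow from the unstable manifold theorem.
\end{proof}

For comparison, we recall why no such solutions exist for $k\leq2$. The identity below is the one used in \cite{Wu2}.

\medskip\noindent{\bf Proof of Theorem \ref{thm:two}:}
Let $u=1/v$ and $Z=(1+|\nabla u|_g^2)/u$. Then $\nabla_g^2u=\frac12Zg-uA_g$. Pair this with the divergence free tensors $g$ and $\sigma_1(A_g)g-A_g$, and integrate. We get $\int Z=\int uH_1$ and $\int ZH_1=\int uH_2$, whence
$$\int_MZ(H_1-1)\,\ud\mu_g=\int_Mu(H_2-H_1)\,\ud\mu_g.$$
If \eqref{eq} holds with $k\leq2$, Newton's inequality $H_2\leq H_1^2$ gives $H_2\leq1\leq H_1$. Hence $H_1=H_2=1$, and $g$ is Einstein.\qed

\section{Applications}\label{sec:3}

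We begin with the model problem which governs \eqref{eq} near a singular orbit of codimension two when $n\to\infty$. For $k\in\{3,4,\dots,\infty\}$ and $\gamma>-k$, put
$$\kappa=1-1/k,\qquad c=1+\gamma/k,\qquad E=c^k,$$
with $\kappa=c=1$ and $E=e^\gamma$ if $k=\infty$. Given $\gamma_0>-k$, we seek an odd function $w(s)$ such that
$$\gamma=\gamma_0+w\tanh s,\qquad\alpha=\frac{w_s}{2},\qquad\beta=\frac{w}{\sinh2s}$$
satisfy
\begin{equation}\label{model}
(c+\kappa\alpha)(c+\kappa\beta)=c^2(1-\kappa+\kappa/E),\qquad c+\kappa\beta>0.
\end{equation}
At $s=0$ we have $\alpha=\beta$, and \eqref{model} determines this value. The function $Y=w/s$ satisfies $sY_s=2\alpha-Y$, and at the initial point the right side has derivative $-2$ in $Y$. So Lemma \ref{lem:start} gives a solution near $s=0$.

\begin{lemma}\label{lem:model}
This solution exists for all $s\geq0$, and the limit
$$\Phi(\gamma_0)=\lim_{s\to\infty}(\gamma+\beta)\cosh^2s$$
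exists and is finite. Moreover:
\begin{enumerate}
\item $\Phi(\gamma_0)>0$ for all $\gamma_0>0$, and $\Phi(\gamma_0)<0$ for small $\gamma_0<0$.
\item If $k<\infty$, then $\Phi(\gamma_0)>0$ for some $\gamma_0\in(-k,0)$.
\item If $k=\infty$, then $\Phi(-\nu)>\Phi(\nu)$ for all large $\nu$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the variable $y=2\log\cosh s$ we have
$$\gamma_y=\alpha+\beta,\qquad\beta=\frac{\gamma-\gamma_0}{2(e^y-1)}.$$
Apply the arithmetic-geometric mean inequality to each side of \eqref{model}, and then use the convexity of $cE^{-\kappa/2}$ in $\gamma$. This gives
$$2c+\kappa(\alpha+\beta)\geq2cE^{-\kappa/2}\geq2c-\kappa\gamma.$$
Hence $q=e^y\gamma$ satisfies $q_y=e^y(\gamma+\alpha+\beta)\geq0$. In particular $\gamma\geq\gamma_0e^{-y}$, and $c$ stays away from zero.

Where $\gamma>\max(\gamma_0,0)$ we have $\beta>0$ and $E>1$, so $\alpha<0$ and $\gamma_y\leq\beta$. Thus $\gamma$ is bounded. Next,
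$$(c+\kappa\beta)_y=\left(\frac1k+\frac{\kappa}{2(e^y-1)}\right)(\alpha+\beta)-\frac{\kappa\beta e^y}{e^y-1},$$
and $\alpha\to+\infty$ as $c+\kappa\beta\to0$. So $c+\kappa\beta$ cannot approach zero in finite time, and the solution is global.

As $y\to\infty$ we have $\beta=O(e^{-y})$ and $\gamma_y=c(1/E-1)+O(e^{-y})$, which forces $\gamma\to0$. Expanding \eqref{model} near $\gamma=\beta=0$ gives
\begin{equation}\label{quad}
\gamma+\gamma_y=O(\gamma^2+\beta^2).
\end{equation}
Therefore $\gamma=O(e^{-3y/4})$, the function $q_y$ is integrable, and
\begin{equation}\label{Phi}
\Phi(\gamma_0)=q(\infty)-\gamma_0/2.
\end{equation}

\emph{Proof of (1).} Since $q(\infty)\geq\gamma_0$, we have $\Phi(\gamma_0)\geq\gamma_0/2$. Now let $\gamma_0<0$ be small. As long as $q\leq0$, both $\gamma$ and $\beta$ are $O(|\gamma_0|e^{-y})$. For $y\leq1$ this follows from smooth dependence on $\gamma_0$, and for $y\geq1$ from $\gamma_0\leq q\leq0$. By \eqref{quad}, $q=\gamma_0+O(\gamma_0^2)$, so $q$ stays negative. Thus $\Phi(\gamma_0)=\gamma_0/2+O(\gamma_0^2)<0$.

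For the other two parts, note that $\gamma_0<0$ implies $w,\beta>0$ for $s>0$. Then \eqref{model} gives
\begin{equation}\label{alpha}
\frac{w_s}{2}=\alpha\geq\frac{c^2}{E(c+\beta)}-\frac c\kappa.
\end{equation}

\emph{Proof of (2).} Suppose that $\Phi\leq0$ on $(-k,0)$. By \eqref{Phi},
\begin{equation}\label{contra}
\gamma_0\leq q\leq\gamma_0/2
\end{equation}
for all $y$, and in particular $c<1$. We let $\mu=1+\gamma_0/k$ tend to zero.

Assume first that $k\geq4$. Since $w_s\geq-3$ and $w(1)\leq k/\tanh1$, the function $w$ is bounded on $[0,1]$ uniformly in $\mu$. So $c\leq\mu+Cs$ and $\beta\leq C/s$ there. As $c^2/E\geq c^{-2}$, inequality \eqref{alpha} gives
$$w(1)\geq\int_0^1\frac{s\,\ud s}{C(\mu+s)^2}-3\longrightarrow\infty,$$
a contradiction.

Now let $k=3$. By \eqref{contra}, a subsequence converges on compact subsets of $\{y>0\}$ to a solution of \eqref{model} with $\gamma_0=-3$ and $-3\leq q\leq-3/2$. Put $X=e^{-y}\in(0,1)$. For this solution $E>0$ and
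\begin{equation}\label{upper}
E\leq1-\tfrac32X+O(X^2)\qquad\text{as }X\to0.
\end{equation}
Since $\beta=3cX/(2(1-X))$, equation \eqref{model} becomes linear in $E=c^3$:
$$\frac{X}{1-X}\frac{\ud E}{\ud X}=\left(1-\frac{3X^2}{2(1-X)^2}\right)E-1.$$
Equivalently,
$$\frac{\ud}{\ud X}\,\frac{E}{X(1-X)^{3/2}e^{X/2}}=-\frac{\phi(X)}{X^2},\qquad\phi(X)=(1-X)^{-1/2}e^{-X/2}.$$
Let $K=\int_0^1(\phi(\xi)-1)\xi^{-2}\ud\xi$. Integrating towards $X=1$ and using $E>0$, we get
$$E\geq X(1-X)^{3/2}e^{X/2}\int_X^1\frac{\phi(\xi)}{\xi^2}\ud\xi=1+(K-2)X+o(X).$$
But $\phi(\xi)-1>\log\phi(\xi)=\sum_{j\geq2}\xi^j/(2j)$, so
$$K>\sum_{j\geq2}\frac{1}{2j(j-1)}=\frac12.$$
This contradicts \eqref{upper}.

\emph{Proof of (3).} Let $\gamma_0=-\nu$. We claim that $w(1)/\nu\to\infty$ as $\nu\to\infty$. Otherwise, since $w_s\geq-2$, we have $w\leq C\nu$ on $[0,1]$ along a sequence, with $C\geq1$. For $s\leq1/(2C)$ we then have $\gamma\leq-\nu/2$, and \eqref{alpha} gives $\alpha\geq se^{\nu/2}/(C'\nu)-1$. After integration this contradicts $w\leq C\nu$.

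So the value $B$ of $\gamma$ at $s=1$ satisfies $B/\nu\to\infty$. Since $\gamma_y\geq-1$, we have $\gamma\geq1$ at some $y\geq B-1$. Hence $\Phi(-\nu)\geq q(\infty)\geq e^{B-1}$.

Now let $\gamma_0=\nu\geq1$. Then $\gamma>0$. Also $w\leq0$, since $\alpha<0$ wherever $w=0$. Thus $1\leq E\leq e^\nu$ and $\beta\leq0$, and \eqref{model} gives
$$\bigl(e^y(E-1)\bigr)_y=e^y\left(\frac{1}{1+\beta}-1+E\beta\right)\leq\frac{e^y\beta^2}{1+\beta}.$$
For $e^y\geq2\nu$ we have $|\beta|\leq\nu e^{-y}\leq1/2$. Integrating from $y=\log(2\nu)$, we get $\Phi(\nu)\leq q(\infty)\leq2\nu e^\nu+\nu$. This is less than $e^{B-1}$ for large $\nu$.
\end{proof}

\medskip\noindent{\bf Proof of Theorem \ref{thm:main}:}

\emph{Step 1. The Einstein metric} (see \cite{BB,PP}). Let $n=2m+2$. Write the round metric of $\mathbb S^{2m+1}/\mathbb Z_m$ as $\bar g_1+\bar g_2$. Here $\bar g_1$ is the part along the Hopf circles, which have length $2\pi/m$, and $\bar g_2$ is the Fubini--Study metric of $\mathbb{CP}^m$. For $|x|<1$ put $r=\sqrt{1-x^2}$, and consider
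$$g_0=\frac{\ud x^2}{U(x)}+\ell^2U(x)\bar g_1+\ell r^2\bar g_2.$$
Its Ricci eigenvalues in the vertical plane and in the horizontal directions are, respectively,
\begin{equation}\label{ricci}
-\frac{U''}{2}+\frac{mxU'}{r^2}+\frac{2mU}{r^4},\qquad\frac{xU'}{r^2}-\frac{(1+(2m-1)x^2)U}{r^4}+\frac{n}{\ell r^2}.
\end{equation}
Let $G$ be the even polynomial with $G(0)=1$ and $G''=2m(1-x^2)^{m-1}$, so that $G-xG'=r^{2m}$. For $x_0\in(0,1)$, put $r_0=r(x_0)$ and
$$\delta=\frac{r_0^n}{G(x_0)}\in(0,1),\qquad\ell=\frac{n}{n-\delta},\qquad X=\frac{\delta G}{r^n},\qquad U=r^2(1-X).$$
Then both expressions in \eqref{ricci} equal $N$. The function $U$ is positive on $(-x_0,x_0)$ and has simple zeros at $\pm x_0$.

Let $t$ be the distance from $\{x=x_0\}$, and set
$$F=\sqrt{1-X},\qquad\vartheta=1+\frac{r^2G'}{nxG}=1+\frac{r^2-\delta/X}{nx^2}.$$
Since $0\leq G'/x\leq2m$, we have $1\leq\vartheta\leq\min\{2,1+r^2/(nx^2)\}$. The metric has the form \eqref{warp} with $f_1=\ell rF$ and $f_2=\sqrt\ell\,r$, and
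\begin{equation}\label{back}
\dot r=xF,\qquad\dot F=\frac{n\vartheta xX}{2r},\qquad h_2=\frac{xF}{r},\qquad h_1-h_2=\frac{\dot F}{F}.
\end{equation}
Near $t=0$ the functions $f_1,F$ are odd and $f_2,r$ are even. So the metric closes smoothly at both ends provided $\dot f_1(0)=\ell n\vartheta(x_0)x_0/2$ equals $m$. This quantity tends to $0$ as $x_0\to0$ and to $m+1$ as $x_0\to1$. We fix $x_0$ so that it equals $m$. This gives an Einstein metric on a simply connected $\mathbb S^2$-bundle over $\mathbb{CP}^m$, symmetric about $\{x=0\}=\{t=T\}$.

The relation $x_0=(1-2/n)/(\ell\vartheta(x_0))$ first gives $x_0\geq1/4$ for large $n$, and then $x_0\to1$. Hence $r_0\to0$ and $\delta\to0$ as $n\to\infty$.

\emph{Step 2. Solutions near the singular orbit.} Suppose that the theorem fails for these metrics along a sequence $(n,k)$ with $n\to\infty$. We may assume that $k$ is constant or that $k\to\infty$, and we use the corresponding model problem. For $b\in\mathbb R$ put $\gamma_0(b)=\lim k(e^{-2b/k}-1)$.

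We will construct solutions $v_b$ on $\{t\leq T\}$ with $v_b(0)=e^{-b/k}$. We claim that, locally uniformly in $b$, they exist for large $n$ and satisfy at $t=T$
\begin{equation}\label{claim}
\begin{gathered}
n(|\zeta|+\theta)\to0,\qquad k\dot v_b-k\sinh(b/k)\to0,\\
r_0^{-n}e^{-nb/k}\,\mm\to\Phi(\gamma_0(b)).
\end{gathered}
\end{equation}
It suffices to prove this when $b$ runs through a convergent sequence, which we now assume. This also shows that $\Phi$ is continuous.

Put $t=2r_0s/n$. By \eqref{back},
$$\Bigl(\frac{r}{r_0}\Bigr)_s=\frac{2xF}{n},\qquad F_s=\frac{r_0x}{r}\left(1-F^2+\frac{r^2(1-F^2)-\delta}{nx^2}\right).$$
So $F\to\tanh s$ and $r/r_0\to1$ smoothly on compact sets, and $(r/r_0)^n\to\cosh^2s$. Introduce $w=2kv\dot v/r_0$, so that
\begin{equation}\label{slow}
(kv^2)_s=\frac{2r_0^2w}{n},\qquad k\dot v^2=\frac{r_0^2w^2}{4kv^2},
\end{equation}
and set
\begin{align*}
\gamma&=k(\lambda_2-1)=k(v^2-1)-k\dot v^2+wr_0h_2,\\
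\alpha&=\frac kn(\lambda_0-\lambda_2)=\frac{w_s}{2}-\frac{2k\dot v^2+wr_0h_2}{n},\\
\beta&=\frac kn(\lambda_1-\lambda_2)=\frac{wF_s}{2F}.
\end{align*}
Only two eigenvalues differ from $\lambda_2$. So by \eqref{expand}, equation \eqref{eq} is exactly
$$\psi(\gamma)+\psi'(\gamma)(\alpha+\beta)+\frac nN\psi''(\gamma)\alpha\beta=0.$$
Its limit is \eqref{model}, and the limiting coefficient of $\alpha$ is $E(c+\kappa\beta)/c^2>0$.

Apply Lemma \ref{lem:start} to $Y=\bigl(w/s,\,k(v^2-v(0)^2)/s^2\bigr)$; in the limit both eigenvalues of $\partial_Y\mathcal G$ are $-2$. We obtain solutions $v_b$ which are smooth and even in $t$, hence smooth across the singular orbit. By continuous dependence, they exist on any fixed interval $0\leq s\leq s_0$ for large $n$, and $w$ converges there to the model solution.

Let $t_0=2r_0s_0/n$ and take $R=rF^{1/N}$. By \eqref{slow}, $k\dot v(t_0)\to0$ and $(v(t_0)/v(0))^n\to1$. Since $\zeta=\gamma+n\beta/N$, at $t_0$ we have
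\begin{equation}\label{inner}
\zeta\to(\gamma+\beta)(s_0),\qquad r_0^{-n}e^{-nb/k}S^n\to\cosh^2s_0\tanh s_0,
\end{equation}
where $\gamma,\beta$ now refer to the model solution.

\emph{Step 3. Continuation to $t=T$.} Take $s_0$ large, so that $X(t_0)\to\cosh^{-2}s_0$ is small. By \eqref{back}, $\ud\log X/\ud\log r=-n\vartheta\leq-n$. On $[t_0,T]$ it follows that
$$R^2+\dot R^2=1+O(X),\qquad\omega\leq X/F\leq CX(t_0)\rho^{-n}.$$
So Lemma \ref{lem:prop} applies, and $\eta$ can be made arbitrarily small by increasing $s_0$. This gives the first two limits in \eqref{claim}. By \eqref{prop2} and \eqref{integral},
$$|\mm(T)-\mm(t_0)|\leq CS(t_0)^nX(t_0)^2,$$
with $C$ independent of $s_0$. Let $n\to\infty$ and then $s_0\to\infty$. By \eqref{inner} and the definition of $\Phi$, we obtain the last limit in \eqref{claim}. The coefficient of $\ddot v$ in \eqref{eq} does not vanish along these solutions, so their Cauchy data at $T$ are continuous in $b$.

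\emph{Step 4. Matching.} For $b,b'>0$, put $v_b^-=v_b$ and $v_{b'}^+(t)=v_{-b'}(2T-t)$. By \eqref{claim},
\begin{equation}\label{mismatch}
\frac{\mm_b^-(T)-\mm_{b'}^+(T)}{r_0^ne^{nb/k}}=\Phi(\gamma_0(b))-e^{-n(b+b')/k}\,\Phi(\gamma_0(-b'))+o(1).
\end{equation}
By Lemma \ref{lem:model}(1), there is a small $b_1>0$ such that this is negative for $b=b_1$, all $b'$ near $b_1$ and all large $n$.

If $k$ is constant, the exponential factor on the right of \eqref{mismatch} tends to zero, and we use Lemma \ref{lem:model}(2). If $k\to\infty$, then $\gamma_0(b)=-2b$, the factor is at most one, and we use Lemma \ref{lem:model}(1) and (3). In both cases there is $b_2>b_1$ such that \eqref{mismatch} is positive for $b=b_2$, all $b'$ near $b_2$ and all large $n$.

Lemma \ref{lem:match}, with a small fixed $\varepsilon$, now gives a nonconstant admissible solution for all large $n$ in the sequence. The manifold is not a sphere, so the resulting metric is not Einstein. This contradicts the choice of the sequence.\qed

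\bigskip

We now state the facts from \cite{Bohm} which we use; see also \cite{Wink}. Let $d_1,d_2\geq2$ with $N=d_1+d_2\leq8$. Let $\bar g_i$ be the unit round metric of $\mathbb S^{d_i}$, and put $c_i=\sqrt{(d_i-1)/(N-1)}$.
\begin{enumerate}
\item[(B1)] There is a sequence of non-round Einstein metrics $g_j$ on $\mathbb S^n$ of the form \eqref{warp}, with $Ric=Ng_j$ and $f_1(0)=f_2(L)=0$, such that $f_2(0)\to0$ and $f_1(L)\to0$.
\item[(B2)] Put $\varrho=f_2(0)$ and $t=\varrho s$. Then $\varrho^{-2}g_j$ converges smoothly on compact sets to a complete Ricci-flat metric $\ud s^2+\hat f_1^2\bar g_1+\hat f_2^2\bar g_2$. As $s\to\infty$, one has $\hat f_i/s\to c_i$ and $\hat f_i'\to c_i$. The analogous statement holds at $t=L$.
\end{enumerate}

\medskip\noindent{\bf Proof of Theorem \ref{thm:Bohm}:}
It suffices to show that every subsequence has a further subsequence for which the conclusion holds. We suppress the index $j$.

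\emph{Step 1. The background.} Define $R$ and $u$ by
$$f_1=c_1Re^{d_2u/N},\qquad f_2=c_2Re^{-d_1u/N},$$
so that $\Sigma=d_1d_2\dot u^2/N$. The tangential Einstein equations are
\begin{equation}\label{tang}
\dot h_i+Nhh_i=(d_i-1)f_i^{-2}-N.
\end{equation}
Their difference is
\begin{equation}\label{ueq}
\ddot u+Nh\dot u=(N-1)R^{-2}\bigl(e^{-2d_2u/N}-e^{2d_1u/N}\bigr).
\end{equation}
Put $D=R^2+\dot R^2-1$. The weighted mean of \eqref{tang}, together with \eqref{riccati}, gives
$$D=\frac{d_1e^{-2d_2u/N}+d_2e^{2d_1u/N}}{N}-1+\frac{R^2\Sigma}{N(N-1)},\qquad\dot D=-\frac2NR\dot R\,\Sigma.$$
Thus $D$ is nonnegative and nonincreasing on $(0,T]$, and it is comparable to $u^2+R^2\dot u^2$ where $D\leq1$. It never vanishes, since otherwise \eqref{ueq} would give $u\equiv0$.

Let $t_0=\varrho s_0$. By (B2), $D(t_0)$ has a limit. This limit is positive for the same reason, and it tends to zero as $s_0\to\infty$.

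Take $s_0$ large. In the variable $\xi=\log R$, for $t_0\leq t\leq T$ and $R$ small, equation \eqref{ueq} reads
$$u_{\xi\xi}+(n-2)u_\xi+2(n-2)u=O\bigl((R^2+\sqrt D)(|u|+|u_\xi|)\bigr).$$
The characteristic roots are
\begin{equation}\label{roots}
z_\pm=-\tfrac{n-2}{2}\pm i\varpi,\qquad\varpi=\tfrac12\sqrt{(n-2)(10-n)}>0.
\end{equation}
So $D$ is comparable to $|u_\xi-z_-u|^2$. While $R$ is below a small constant, the logarithmic derivative of the latter in $\xi$ is within $1/2$ of $2-n$. For larger $R$ we have $|\dot D|\leq CD$. Put $\delta^2=D(T)$. We conclude that on $[t_0,T]$, with $C$ independent of $j$ and $s_0$,
\begin{equation}\label{decay}
\omega^2\leq D\leq CD(t_0)\rho^{5/2-n},\qquad D\leq C\delta^2R^{3/2-n}.
\end{equation}
The same argument applies from $t=L$.

By the first estimate in \eqref{decay}, $D\to0$ wherever $R$ stays away from zero. Using $\dot R^2=1+D-R^2$ and \eqref{riccati}, we get $\delta\to0$, $T\to\pi/2$, $L\to\pi$, and $R\to\sin t$ in $C^1_{loc}(0,\pi)$. Along a subsequence, $u/\delta$ converges in $C^1_{loc}(0,\pi)$ to a nonzero solution of
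$$\ddot u_*+N\cot t\;\dot u_*+\frac{2(N-1)}{\sin^2t}u_*=0.$$
Both endpoints are regular singular points with exponents \eqref{roots}. Hence $W=\dot u_*^2\sin^nt$ is bounded, and for some $A>0$ and $\varphi\in\mathbb R$,
\begin{equation}\label{W}
W=A\bigl(1+\cos(2\varpi\log t+\varphi)\bigr)+o(1)\qquad\text{as }t\to0.
\end{equation}

\emph{Step 2. Solutions near the singular orbit.} Prescribe $v(0)=e^{-a}$, and put $\mu=e^{-2a}$ and $w=2v\dot v/\varrho$. Then $(v^2)_s=\varrho^2w$. In the limit $\varrho\to0$, the eigenvalues are
$$\lambda_0=\mu+w_s,\qquad\lambda_i=\mu+w\hat h_i,\qquad\hat h_i=\hat f_i'/\hat f_i.$$
The Ricci-flat version of \eqref{tang} gives $\hat h_i>0$, and (B2) gives $s\hat h_i\to1$.

Let $\lambda'\in\mathbb R^N$ denote the tangential eigenvalues. Admissible solutions of \eqref{eq} are described by
$$\lambda'\in\Gamma_{k-1},\qquad\lambda_0=\Lambda(\lambda'):=\frac{\binom nk-\sigma_k(\lambda')}{\sigma_{k-1}(\lambda')}.$$
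By ellipticity, $\Lambda$ is decreasing in each variable. It tends to $+\infty$ at $\partial\Gamma_{k-1}$, where $\sigma_{k-1}=0$ and $\sigma_k\leq0$. The limit equation for $Y=w/s$ is
\begin{equation}\label{Yeq}
sY_s=\Lambda(\lambda')-\mu-Y,\qquad\lambda_i=\mu+Ys\hat h_i.
\end{equation}
At $s=0$, $d_1+1$ eigenvalues equal $\mu+Y$ and the others equal $\mu$. This vector is admissible for $Y$ in a half-line, on which $H_k$ increases from $0$ to $\infty$. This determines $Y(0)$. By the symmetry of $H_k$, the right side of \eqref{Yeq} has derivative $-d_1-1$ in $Y$ at this point. So Lemma \ref{lem:start} applies.

The solution is global. Indeed, the condition $\lambda'\in\Gamma_{k-1}$ reads $w>w_-(s)$, with $w_-$ locally Lipschitz, and $w_s\to+\infty$ at this boundary. On the other hand, $w_s$ is bounded above where $w\geq0$.

The right side of \eqref{Yeq} is decreasing in $Y$. For fixed $c=\mu+Y>0$, it tends to $\frac nk(1-c^k)c^{1-k}$ as $s\to\infty$. Hence $Y\to1-\mu$ and $\tau\to1$.

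As in Step 2 of the previous proof, for large $j$ we obtain smooth solutions on $\{t\leq t_0\}$ which converge to this one. By \eqref{decay} and $n\geq5$, Lemma \ref{lem:prop} applies with $b=ka$, and $\eta$ is arbitrarily small when $s_0$ is large. So the solutions extend to $T$. Away from $t=0$ they converge in $C^1$ to
$$V_a=\cosh a-\sinh a\cos t,$$
and $|\zeta|+\theta\to0$. These statements are locally uniform in $a$, since $a$ may run through a convergent sequence. We call these solutions $v_{ka}^-$. Starting from $v(L)=e^a$, we obtain in the same way solutions $v_{ka}^+$ on $\{t\geq T\}$ converging to $V_a$.

\emph{Step 3. The masses.} Fix a large $s_0$. The second estimate in \eqref{decay} gives $R(t_0)^{n-3/2}=O(\delta^2)$, so
$$\mm(t_0)=O(R(t_0)^n)=o(\delta^2).$$
Together with \eqref{prop2}, it also gives $|\dot\mm|\leq C\delta^2R^{1/2}$. We may therefore use dominated convergence in \eqref{mass2}. For $S=\sin t/V_a$ we have $V_a\dot V_a\dot S/S=1-V_a\cosh a$. Thus, locally uniformly in $a$ and $a'$,
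\begin{equation}\label{mismatch2}
\frac{N^2}{2kd_1d_2\delta^2}\bigl(\mm_{ka}^-(T)-\mm_{ka'}^+(T)\bigr)\longrightarrow\int_0^{\pi/2}J_a\,\ud t+\int_{\pi/2}^\pi J_{a'}\,\ud t,
\end{equation}
where
$$J_a=WV_a^{1-n}\dot V_a\,\bigl(k-2-(k-1)V_a\cosh a\bigr).$$

\emph{Step 4. The change of sign.} Let $\Psi(a)=\int_0^\pi J_a\,\ud t$. As $a\to0^+$, the last factor of $J_a$ tends uniformly to $-1$. Hence $\Psi(a)<0$ for small $a>0$.

For large $a$, substitute $V_a=e^{-a}(1+x)$. For fixed $x$ this gives $t=2e^{-a}\sqrt x\,(1+o(1))$. By \eqref{W} and dominated convergence, there is a constant $\varphi'$ such that
$$e^{(2-n)a}\Psi(a)=\frac A2\left(I(0)+\mathrm{Re}\bigl(e^{i(\varphi'-2\varpi a)}I(i\varpi)\bigr)\right)+o(1)$$
as $a\to\infty$, where
\begin{align*}
I(z)&=\int_0^\infty x^z(1+x)^{1-n}\bigl(k-3-(k-1)x\bigr)\,\ud x\\
&=\frac{\Gamma(1+z)\Gamma(n-3-z)}{\Gamma(n-1)}\bigl((k-3)(n-4)-2-2(k-2)z\bigr).
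\end{align*}
Our assumptions give $(k-3)(n-4)\geq2$. So $I(0)\geq0$ and $I(i\varpi)\neq0$, and $\Psi$ is positive somewhere. By \eqref{mismatch2} and Lemma \ref{lem:match}, there is a nonconstant admissible solution for all large $j$. Since $g_j$ is not round, the resulting metric is not Einstein. A fixed rescaling makes its $\sigma_k$-curvature equal to one.

If $(n,k)=(5,5)$ or $(6,4)$, then $I(0)=0$, and $\Psi$ changes sign infinitely often. Choose any finite number of disjoint intervals on each of which $\Psi$ has opposite signs at the endpoints. For large $j$, each interval gives a solution, and these solutions have different values of $v(0)$.\qed

\begin{thebibliography}{99}
\bibitem{BB} L. B\'erard-Bergery, Sur de nouvelles vari\'et\'es riemanniennes d'Einstein, Inst. \'Elie Cartan 6, Univ. Nancy, 1982, 1--60.
\bibitem{Bohm} C. B\"ohm, Inhomogeneous Einstein metrics on low-dimensional spheres and other low-dimensional spaces, Invent. Math. 134 (1998), 145--176.
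\bibitem{CNS} L. Caffarelli, L. Nirenberg, J. Spruck, The Dirichlet problem for nonlinear second order elliptic equations III, Acta Math. 155 (1985), 261--301.
\bibitem{Case} J. Case, The Obata--V\'etois argument and its applications, J. Reine Angew. Math. 815 (2024), 23--40.
\bibitem{CGY} S.-Y. A. Chang, M. Gursky, P. Yang, Entire solutions of a fully nonlinear equation, in: Lectures on partial differential equations, Int. Press, 2003, 43--60.
\bibitem{CHY} S.-Y. A. Chang, Z.-C. Han, P. Yang, Classification of singular radial solutions to the $\sigma_k$ Yamabe equation on annular domains, J. Differential Equations 216 (2005), 482--501.
\bibitem{Gursky} M. Gursky, Uniqueness of the functional determinant, Comm. Math. Phys. 189 (1997), 655--665.
\bibitem{GS} M. Gursky, J. Streets, A formal Riemannian structure on conformal classes and uniqueness for the $\sigma_2$-Yamabe problem, Geom. Topol. 22 (2018), 3501--3573.
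\bibitem{LiLi} A. Li, Y. Y. Li, On some conformally invariant fully nonlinear equations, Comm. Pure Appl. Math. 56 (2003), 1416--1464.
\bibitem{LW} M. Li, J. Wei, A remark on Case--Gursky--V\'etois identity and its applications, arXiv:2410.09393.
\bibitem{LinWu} D. Lin, W. Wu, Rigidity of conformal metrics with constant sixth-order $Q$-curvature, arXiv:2610.06573.
\bibitem{Obata} M. Obata, The conjectures on conformal transformations of Riemannian manifolds, J. Differential Geom. 6 (1971/72), 247--258.
\bibitem{PP} D. Page, C. Pope, Inhomogeneous Einstein metrics on complex line bundles, Classical Quantum Gravity 4 (1987), 213--225.
\bibitem{Vetois} J. V\'etois, Uniqueness of conformal metrics with constant Q-curvature on closed Einstein manifolds, Potential Anal. 61 (2024), 485--500.
\bibitem{Via} J. Viaclovsky, Conformal geometry, contact geometry, and the calculus of variations, Duke Math. J. 101 (2000), 283--316.
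\bibitem{Wink} M. Wink, Cohomogeneity one Ricci solitons from Hopf fibrations, arXiv:1706.09712.
\bibitem{Wu1} W. Wu, A sharp threshold for mixed $Q$-curvature rigidity, arXiv:2609.10527.
\bibitem{Wu2} W. Wu, Rigidity, sharp inequalities, and stability for $\sigma_2$-curvature by a reference curvature technique, arXiv:2609.10523.
\end{thebibliography}
\end{document}
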